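\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\tmix}{t_{\textsc{mix}}}
\newcommand{\gap}{\mathtt{gap}}
\DeclareMathOperator{\wt}{wt}

\title[Slow mixing of FK dynamics in high dimensions]{Exponentially slow mixing of FK dynamics \\ on high-dimensional tori for every $q>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

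\begin{document}

\begin{abstract}
On the complete graph, the Glauber and Chayes--Machta dynamics for the FK model are exponentially slow at criticality for every real $q>2$, as shown by Gheissari, Lubetzky and Peres (2017). High-dimensional tori are expected to behave in the same way. Borgs, Chayes and Tetali (2012) proved such a slowdown for Swendsen--Wang dynamics on $(\Z/L\Z)^d$, and Gheissari and Sinclair extended it to non-integer $q$, but both results require $q$ to be large in terms of $d$. Here we show that the mean-field threshold is the right one: for every real $q>2$ and all $d\geq d_0(q)$, these dynamics have $\tmix=\exp(\Theta(L^{d-1}))$ at $p=p_c$. The bottleneck is the number of vertices in large clusters, and we control it by replacing reflection positivity, which fails for non-integer $q$, with an inequality for graph covers.
\end{abstract}

\maketitle

\section{Introduction}

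The FK (random cluster) model on a finite graph $G=(V,E)$, with parameters $p\in(0,1)$ and $q\geq1$, is the distribution on sets $\omega\subset E$ of open edges given by
\[
\pi(\omega)=Z(G)^{-1}v^{|\omega|}q^{k(\omega)}\,,\qquad v=\tfrac p{1-p}\,,
\]
where $k(\omega)$ counts the connected components (clusters) of $(V,\omega)$. For integer $q$ it is coupled to the $q$-state Potts model, and this coupling underlies the Swendsen--Wang algorithm~\cite{SW}. For general $q$, the standard samplers are Glauber dynamics and Chayes--Machta dynamics~\cite{CM} (see~\S\ref{sec:prelims}). All three were expected to overcome the bottlenecks between the ordered Potts phases. However, at a discontinuous phase transition they face a further bottleneck, between order and disorder.

Gore and Jerrum~\cite{GJ} discovered this obstruction on the complete graph for integer $q\geq3$, and Blanca and Sinclair~\cite{BS} extended it to all real $q>2$. Gheissari, Lubetzky and Peres~\cite{GLP} then showed that the mixing time $\tmix$ is exponential in the number of vertices for every $q>2$. See~\cite{CGG} for the analogue on random regular graphs.

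On the torus $T_L=(\Z/L\Z)^d$ the problem has been harder. Following~\cite{BCF}, Borgs, Chayes and Tetali~\cite{BCT} proved that Swendsen--Wang dynamics has $\tmix=\exp(\Theta(L^{d-1}))$ at the critical point $p_c=p_c(q,d)$ for integer $q\geq q_0(d)$. Gheissari and Sinclair~\cite{GS} deduced slow mixing of Glauber dynamics for real $q\geq q_0(d)$, and showed that it mixes rapidly for all $p<p_c$. In the plane, the slowdown is known for all $q>4$ (see~\cite{GL}). In high dimensions, phase coexistence, and with it slow mixing, is expected as soon as $q>2$ (cf.~\cite[\S1.3]{GS}). The large-$q$ expansions behind~\cite{BCT,GS} do not reach this range. The known tool for moderate $q$ is reflection positivity, with which Biskup and Chayes~\cite{BC} exhibited a discontinuous transition for integer $q\geq3$ and large $d$. That tool is unavailable for non-integer $q$, as shown by Biskup~\cite{Bi}.

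Our main result establishes the slowdown in the full range predicted by the mean-field model.

\begin{maintheorem}\label{thm:main}
Fix a real $q>2$. There exists $d_0(q)$ such that for every $d\geq d_0$ there are $c,C>0$ for which the following holds. For all large $L$, Glauber dynamics for the FK model on $(\Z/L\Z)^d$ at $p=p_c(q,d)$ satisfies
\[
\exp(cL^{d-1})\leq\tmix\leq\exp(CL^{d-1})\,.
\]
The same bounds hold for Chayes--Machta dynamics and, if $q$ is an integer, for Swendsen--Wang dynamics.
\end{maintheorem}

The upper bound is known, and our contribution is the lower bound. As in~\cite{GLP}, it rests on a large deviation estimate for the set of vertices in large clusters,
\[
S_M=S_M(\omega)=\{x:|\cC_x|>M\}\,,
\]
where $\cC_x$ is the cluster of $x$. Let $\pi^0$ and $\pi^1$ be the free and wired measures on $\Z^d$, let $\theta^i(p)=\pi^i(|\cC_0|=\infty)$, and let $\Lambda_L=\{1,\ldots,L\}^d$.

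\begin{maintheorem}\label{thm:ld}
Let $q>2$, $d\geq d_0(q)$ and $p=p_c(q,d)$. Then $\theta^1(p)>0$, and there exists $c>0$ such that for every $\alpha\in(0,1)$ there is an $M$ for which, for all large $L$,
\begin{equation}\label{eq:ld}
\pi^0\big(|S_M\cap\Lambda_L|\geq\alpha L^d\big)\leq\exp\big(-c\,\alpha^{1-1/d}L^{d-1}\big)\,.
\end{equation}
\end{maintheorem}

The passage from this estimate to slow mixing works in every dimension.

\begin{maintheorem}\label{thm:criterion}
Let $d\geq2$, $q>1$ and $p\in(0,1)$. Suppose that $\theta^1(p)>0$ and that~\eqref{eq:ld} holds in the sense of Theorem~\ref{thm:ld}. Then Glauber dynamics on $T_L$ has spectral gap at most $\exp(-c'L^{d-1})$ for some $c'>0$ and all large $L$.
\end{maintheorem}

We do not compute $d_0(q)$. For small $d\geq3$ and moderate $q$, we obtain only the conditional statement of Theorem~\ref{thm:criterion}.

Before describing the proofs, we recall the idea of~\cite{GLP}. If the color classes are balanced, then percolation within a class is subcritical, so $|S_M|$ is small. If $|S_M|$ is small, then coloring the clusters at random produces balanced classes. Both implications fail only with exponentially small probability. This is the gain from tracking $|S_M|$ rather than the largest cluster. We apply these two implications inside blocks of side $d^2$, and find that a block in which the local color density is nearly constant contains either very few or many vertices of $S_M$.

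What has no mean-field counterpart is the cost of an interface between the two kinds of blocks. A flat interface costs only order $1/d$ per site, which is also the size of the error in the mean-field approximation. We therefore use an exact inequality. Take many copies of a configuration with an interface, cut the edges across the interface, and reconnect each endpoint to the same site in another copy. This raises the weight, and the resulting graph is a cover of the torus. By a theorem of Ruozzi~\cite{Ru}, the partition function of a cover is at most that of the disjoint copies, so the interface must have been unlikely (Lemma~\ref{lem:rewire}). This gives a Peierls estimate in~\S\ref{sec:peierls}, which we upgrade to~\eqref{eq:ld} in~\S\ref{sec:free} using the FKG inequality. Theorem~\ref{thm:criterion} is proved first, in~\S\ref{sec:slow}. There the exponent $1-1/d$ in~\eqref{eq:ld} beats the cost of cutting the torus open, so we never need to compare the weights of the two phases precisely.

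Several other ingredients are borrowed. The two-coloring of clusters is from~\cite{BGJ}, and its approximation by a two-spin system appears in~\cite{BBC}. Lemma~\ref{lem:net} combines the low-rank nets of~\cite{CD,BM} with successive approximation in the spirit of~\cite{Sa}. The parity argument for contours follows~\cite{Ti}, and the binary trees in~\S\ref{sec:trees} are as in~\cite{Ra}.

\section{Preliminaries}\label{sec:prelims}

We write $\pi$ and $Z_L$ for the FK measure and partition function on $T_L$. Let $D$ be the transition kernel of simple random walk. Pairing the steps of a closed walk into opposite steps shows that, on $\Z^d$ and on all large tori,
\begin{equation}\label{eq:return}
D^{2s}(x,y)\leq D^{2s}(0,0)\leq(s/d)^s\,.
\end{equation}
The edge boundary $\partial Y$ of a finite set $Y\subset\Z^d$ satisfies $|\partial Y|\geq|Y|^{1-1/d}$. If $Y$ is a subset of a box $Q$ and $y=\min\{|Y|,|Q\setminus Y|\}$, then the number of edges between $Y$ and $Q\setminus Y$ is at least $c_d\,y^{1-1/d}$ when $Q$ is a cube. By the Efron--Stein inequality, it is at least $y/b$ when all sides of $Q$ are at most $2b$.

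\subsubsection*{The FK model}
We use the following standard facts for $q\geq1$; see~\cite[Chapters 3--5]{Gr}. Given all other edges, an edge is open with probability $v/(1+v)$ if its endpoints are otherwise connected, and $v/(q+v)$ if not. In particular this probability is at most $v$. The FKG inequality holds, also after conditioning on the states of finitely many edges. The FK measure on a finite subgraph of $\Z^d$ is dominated by $\pi^0$, and the wired measure on a box dominates $\pi^1$. The measure $\pi^0$ is translation invariant and mixing.

On increasing local events, both $\pi^0$ and $\pi^1$ are nondecreasing in $p$, the former is left-continuous and the latter is right-continuous. They coincide for all but countably many $p$, and whenever $\theta^1(p)=0$. When they coincide, the torus measures converge to them. Both $\theta^0$ and $\theta^1$ vanish for $p<p_c$ and are positive for $p>p_c$. Finally, indexing the measures by $v$, the free energy is
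\begin{equation}\label{eq:free}
f:=\lim_{L\to\infty}L^{-d}\log Z_L=\log q+d\int_0^v\pi^0_u(e\text{ open})\,\frac{du}u\,.
\end{equation}

\subsubsection*{Graph covers}
A graph $\hat G$ is a \emph{$j$-cover} of $G$ if there is a $j$-to-one homomorphism $\hat G\to G$ that is bijective on the neighborhood of every vertex. In the next statement each edge may have its own weight $v_e\geq0$, and edges of $\hat G$ inherit the weights of their images.

\begin{proposition}[{\cite[Theorem~3.4 and Lemma~5.1]{Ru}}]\label{prop:cover}
If $q\geq1$ and $\hat G$ is a $j$-cover of $G$, then $Z(\hat G)\leq Z(G)^j$.
\end{proposition}

\subsubsection*{Coloring the clusters}
Let $q>2$ and $w=q-1$. Following~\cite{BGJ}, color each cluster independently red with probability $1/q$ and blue otherwise, and set $\sigma_x=\one\{x\text{ is red}\}$. The joint law is $\P(\sigma,\omega)=\wt(\sigma,\omega)/Z(G)$, where
\[
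\wt(\sigma,\omega)=v^{|\omega|}w^{\#\{\text{blue clusters}\}}
\]
if $\sigma$ is constant on clusters, and the weight is zero otherwise. Given $\sigma$, the edges between red vertices are open independently with probability $p$. Opening a red edge multiplies the weight by $v$. Opening a blue edge multiplies it by $v/w$, or by $v$ if the edge closes a cycle. Hence adding an edge $xy$ to the graph, and summing over its state, multiplies the weight by at least $K(\sigma_x,\sigma_y)$, where
\[
K(1,1)=1+v\,,\qquad K(0,0)=1+v/w\,,\qquad K(0,1)=K(1,0)=1\,.
\]

\subsubsection*{The dynamics and their spectral gaps}
Glauber dynamics resamples a uniformly chosen edge from its conditional law. Chayes--Machta dynamics colors the clusters as above and resamples the edges between red vertices. Swendsen--Wang dynamics, for integer $q$, performs percolation within each of the $q$ color classes and then recolors the clusters uniformly. The mixing time is the time needed to come within total variation distance $1/(2e)$ of equilibrium from every initial state.

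These chains are reversible with nonnegative spectrum, so (see~\cite{LPW})
\begin{equation}\label{eq:gap}
\gap^{-1}-1\leq\tmix\leq\gap^{-1}\log\frac{2e}{\pi_{\min}}+1\,,\qquad
\gap\leq\frac{Q(\cA,\cA^c)}{\pi(\cA)\pi(\cA^c)}\,,
\end{equation}
where $Q(\cA,\cA^c)$ is the stationary probability of a step from the set $\cA$ to its complement. By~\cite{Ul} and~\cite{BS}, for fixed $p$ and $q$ the three gaps agree up to a factor $O(|E|\log|E|)$ on every graph. By~\cite{GeS}, the inverse gap of the single-edge dynamics is at most a polynomial in $|E|$ times an exponential in the linear width of the graph. Ordering the edges by their first coordinate shows that $T_L$ has linear width $O(L^{d-1})$. This gives the upper bounds in Theorem~\ref{thm:main}, and reduces the lower bounds to Theorems~\ref{thm:ld} and~\ref{thm:criterion}.

\section{Slow mixing from a bound on $S_M$}\label{sec:slow}

In this section $d,q,p$ are as in Theorem~\ref{thm:criterion}, and $C$ denotes constants depending only on them. Fix a small $\alpha>0$, take $M$ from~\eqref{eq:ld}, and let $L$ be large. Write $N=L^d$ and $g=\alpha\log(1/\alpha)L^{d-1}$, and let $\epsilon_L$ be the left side of~\eqref{eq:ld}. Since $\alpha$ is arbitrary in~\eqref{eq:ld}, the ergodic theorem gives $\theta^0(p)=0$.

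Let $W\subset T_L$ be the set of vertices with some coordinate equal to $0$, and define
\[
\cA=\{|S_M|\leq3\alpha N\}\,,\quad\cB=\{2\alpha N<|S_M|\leq3\alpha N\}\,,\quad\cW=\{S_M\cap W=\emptyset\}\,.
\]
Changing one edge changes $|S_M|$ by at most $2M$, so Glauber dynamics can leave $\cA$ only from $\cB$.

\begin{lemma}\label{lem:cut}
We have $\pi(\cA)\leq e^{Cg}\pi(\cW)$ and $\pi(\cB\mid\cA)\leq e^{Cg}\epsilon_L$.
\end{lemma}
\begin{proof}
For $\omega\in\cA$, at least half of the translates of $\omega$ satisfy $|S_M\cap W|\leq6\alpha|W|$. As $\cA$ and $\cB$ are translation invariant, we may impose this condition at the cost of a factor $2$. Now close all edges meeting $S_M\cap W$. The result lies in $\cW$. This map changes at most $C\alpha L^{d-1}$ of the $O(L^{d-1})$ edges meeting $W$. It is therefore at most $e^{Cg}$-to-one, it changes weights by at most $e^{Cg}$, and it changes $|S_M|$ by $o(N)$. Thus
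\[
\pi(\cA)\leq e^{Cg}\pi(\cW)\,,\qquad\pi(\cB)\leq e^{Cg}\pi(\cW,\,|S_M|\geq\alpha N)\,.
\]
Condition on $\cW$ and on the clusters meeting $W$. The rest of the configuration contains $S_M$, and it has the FK law on a subgraph of $\Lambda_L$, which is dominated by $\pi^0$. Hence $\pi(|S_M|\geq\alpha N\mid\cW)\leq\epsilon_L$. In particular $\pi(\cA)\geq\frac12\pi(\cW)$, and the lemma follows.
\end{proof}

It remains to show that $\cA^c$ is not too unlikely. We first bound the weight of $\cW$.

\begin{lemma}\label{lem:weight}
We have $Z_L\,\pi(\cW)\leq\exp(Nf+o(L^{d-1}))$.
\end{lemma}
\begin{proof}
Differentiating in the edge weight gives
\[
\log\big(Z_L\pi(\cW)\big)=N\log q+\int_0^v\sum_e\pi_u(e\text{ open}\mid\cW)\,\frac{du}u\,.
\]
If $e$ is farther than $M$ from $W$, the domination used in Lemma~\ref{lem:cut} gives $\pi_u(e\text{ open}\mid\cW)\leq\pi^0_u(e\text{ open})$.

For each of the other $O(ML^{d-1})$ edges $e$, take a box of fixed radius $r>M$ around $e$ and reveal the clusters of all vertices outside it. If these clusters miss both endpoints of $e$, then the rest has the FK law on a subgraph of the box, conditioned on a decreasing event. In that case $e$ is open with probability at most $\pi^0_u(e\text{ open})$. Otherwise an endpoint of $e$ is in a cluster of size at least $r$. Given $\cW$, this has probability at most $a_r:=2\pi_v^0(|\cC_0|\geq r)$, by the same domination. Moreover $\pi_u(e\text{ open}\mid\cW)\leq u$ by the FKG inequality.

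Comparing with~\eqref{eq:free}, the total error is at most $O(ML^{d-1})\int_0^v\min\{u,a_r\}\,du/u$. Since $\theta^0(p)=0$, the integral tends to $0$ as $r\to\infty$.
\end{proof}

\begin{lemma}\label{lem:other}
We have $\pi(\cA^c)\geq e^{-Cg}$.
\end{lemma}
\begin{proof}
For $t>0$ define
\[
H(\omega)=\sum_{\cC}\log\frac{q-1+e^{t|\cC|}}q\,,\qquad Z_L(t)=Z_L\,\pi[e^H]\,,
\]
where the sum is over clusters. Each summand is at least $t|\cC|/q$ and at least $t|\cC|-\log q$. It is at most $t|\cC|$ and at most $t|\cC|/q+t^2|\cC|^2$.

The quantity $qZ_L(t)$ is the partition function of $T_L$ together with a ghost vertex, joined to every site by an edge of weight $e^t-1$. A $j^d$-cover of this graph is given by $T_{jL}$ with one ghost for each of its $j^d$ cubes of side $L$. Identifying these ghosts can only decrease the number of clusters. Proposition~\ref{prop:cover} therefore gives $qZ_{jL}(t)\leq(qZ_L(t))^{j^d}$.

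On $T_{jL}$, condition on all edges meeting the coordinate hyperplanes being open, an event of probability $e^{-O((jL)^{d-1})}$. The remaining edges have the wired law on a box, so the cluster of the hyperplanes has expected density at least $\theta^1(p)$. Put $\theta'=(1-\frac1q)\theta^1(p)>0$. Applying Jensen's inequality and letting $j\to\infty$, we obtain
\begin{equation}\label{eq:ghost}
Z_L(t)\geq q^{-1}\exp\big(N(f+t/q+t\theta')\big)\,.
\end{equation}

Take $t=C_1g/N$. On $\cA$ we have $H\leq tN(1/q+tM+3\alpha)\leq tN(1/q+\theta'/2)$, provided $\alpha$ is small and $L$ is large. By Lemmas~\ref{lem:cut} and~\ref{lem:weight}, $Z_L\pi(\cA)\leq e^{Nf+Cg}$. For $C_1$ large, $\cA$ thus contributes to $Z_L(t)$ at most half of the right side of~\eqref{eq:ghost}. Since always $H\leq tN$, it follows that
\[
Z_L\pi(\cA^c)\geq(2q)^{-1}e^{Nf-tN}\geq e^{-Cg}Z_L\pi(\cA)\,.\qedhere
\]
\end{proof}

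\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:criterion}}}]
By~\eqref{eq:gap} and Lemmas~\ref{lem:cut} and~\ref{lem:other},
\[
\gap\leq\frac{\pi(\cB\mid\cA)}{\pi(\cA^c)}\leq\exp\Big(\big(C\alpha\log(1/\alpha)-c\alpha^{1-1/d}\big)L^{d-1}\Big)\,.
\]
The coefficient of $L^{d-1}$ is negative for small $\alpha$.
\end{proof}

\section{The cost of an order--disorder interface}\label{sec:peierls}

From now on $q>2$ is fixed, $w=q-1$ and $\lambda=2dv$. The mean-field critical point $\lambda_c=2(q-1)\log(q-1)/(q-2)$ satisfies $2<\lambda_c<q$ (see~\cite{GLP}). Fix $\lambda_+\in(\lambda_c,q)$ and assume that $\lambda\in[\frac14,\lambda_+]$. Define
\[
h=D\sigma\,,\qquad\Psi(t)=\frac{e^{\lambda t}}{e^{\lambda t}+we^{\lambda(1-t)/w}}\,.
\]
Here $h_x$ is the fraction of red neighbors of $x$, and $\Psi(h_x)$ will approximate the conditional probability that $x$ is red. We have $0<\Psi'\leq q$, $\Psi(1/q)=1/q$ and $\Psi'(1/q)=\lambda/q<1$. Thus we can fix $\kappa\in(0,1)$ such that, for all $\lambda$ in our range,
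\begin{equation}\label{eq:kappa}
\lambda_+(\tfrac1q+\kappa)<1\,,\qquad t-\Psi(t)\geq\kappa^2\quad\text{for }t\in[\tfrac1q+\kappa,\tfrac1q+2\kappa]\,.
\end{equation}
Next fix $\epsilon\in(0,\kappa/4)$, small in terms of $q$ as required in Lemmas~\ref{lem:point} and~\ref{lem:paths}. Then fix integers $r$ and $M$ with
\begin{equation}\label{eq:M}
\big(\lambda_+(\tfrac1q+\kappa)\big)^r+rq^r/M\leq\epsilon/(20q)\,.
\end{equation}
None of these constants depends on $d$, which is taken large last. Until \S\ref{sec:trees}, the constants $c,C$ and those implicit in $O(\cdot)$ depend only on $q$, and $o(1)$ refers to $d\to\infty$.

Tile $\Z^d$ by cubes of side $b=d^2$, called \emph{blocks}. A block $\Lambda$ is \emph{low} if $|S_M\cap\Lambda|\leq\epsilon b^d$, and \emph{high} if $|S_M\cap\Lambda|\geq\kappa b^d$. A \emph{domino} is a union of two adjacent blocks. It is \emph{mixed} unless its blocks are both low or both high. The goal of this section is the following Peierls estimate.

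\begin{proposition}\label{prop:peierls}
Let $d\geq d_0(q)$, and let $U$ be a union of finitely many disjoint dominoes, with $|U|=n$. Then on $T_L$, for all large even $L$,
\[
\pi(\text{all these dominoes are mixed})\leq\exp(-n/d^{60})\,.
\]
\end{proposition}

Let $U_j$ be the set of sites whose ball of radius $j$, in the graph distance, lies within one of the dominoes. For fixed $j$ we have $|U\setminus U_j|=O(n/d)$.

\subsection{Rewiring an interface}
For an edge set $F$, let $c_F(\sigma,\omega)$ be the amount by which the number of independent blue cycles drops when the edges of $F$ are closed. Put $\beta=\log(1+v)+\log(1+v/w)$, so that $\beta\geq1/(8d)$.

\begin{lemma}\label{lem:rewire}
Let $F$ be a set of edges of $T_L$ and let $m:T_L\to[0,1]$. Suppose that every configuration in an event $\cE$ satisfies $c_F\leq a$ and
\begin{equation}\label{eq:gain}
\sum_{xy\in F}\Big(\sigma_xm_x+\sigma_ym_y-\sigma_x\sigma_y-\tfrac12(m_x^2+m_y^2)\Big)\geq\Delta\,.
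\end{equation}
Then $\P(\cE)\leq w^ae^{-\beta\Delta}$.
\end{lemma}
\begin{proof}
Let $\cE'$ be the set of configurations $\xi=(\sigma,\omega\setminus F)$ with $(\sigma,\omega)\in\cE$, and put
\[
Z'=\sum_{\xi\in\cE'}\wt(\xi)\prod_{xy\in F}K(\sigma_x,\sigma_y)\,.
\]
Summing over the states of the edges in $F$ gives $Z_L\P(\cE)\leq w^aZ'$. Let $\nu$ be the probability measure on $\cE'$ proportional to the summands, and let $\bar m_x=\nu[\sigma_x]$.

Let $\mathfrak G$ be the group of maps $z\mapsto z_0\pm z$ of $T_L$. For an edge $e=xy$, the involution $\rho_e(z)=x+y-z$ exchanges $x$ and $y$. Define a graph $\hat G$ on $T_L\times\mathfrak G$ as follows. For $e=xy\notin F$, join $(x,\phi)$ to $(y,\phi)$. For $e=xy\in F$, join instead $(x,\phi)$ to $(x,\phi\rho_e)$ and $(y,\phi)$ to $(y,\phi\rho_e)$. Since $\phi\rho_e(x)=\phi(y)$, the map $(x,\phi)\mapsto\phi(x)$ makes $\hat G$ a $|\mathfrak G|$-cover of $T_L$.

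To bound $Z(\hat G)$ from below, place a configuration from $\cE'$ on each sheet $T_L\times\{\phi\}$, and then add the rewired edges. Each of them contributes at least its factor $K$. Now
\[
\log K(s,t)=\beta st+(1-s-t)\log(1+v/w)\,,
\]
and the sum of the second terms is unchanged by the rewiring, because all degrees are preserved. Apply Jensen's inequality, with the sheets independent and of law $\nu$. As there are $|\mathfrak G|/2$ pairs $\{\phi,\phi\rho_e\}$ for each $e$,
\[
Z(\hat G)\geq(Z')^{|\mathfrak G|}\exp\Big(\beta|\mathfrak G|\sum_{xy\in F}\big(\tfrac12(\bar m_x^2+\bar m_y^2)-\nu[\sigma_x\sigma_y]\big)\Big)\,.
\]
Since $\bar m_x^2\geq2\bar m_xm_x-m_x^2$, the last sum is at least $\Delta$ by~\eqref{eq:gain}. Proposition~\ref{prop:cover} gives $Z'\leq Z_Le^{-\beta\Delta}$.
\end{proof}

\subsection{Local equilibrium}
Call a site \emph{crowded} if a single blue cluster contains more than $\sqrt d$ of its neighbors. Away from crowded sites, the colors behave like a two-spin system.

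\begin{lemma}\label{lem:local}
Fix $\delta>0$ and let $d$ be large in terms of $\delta$.

\emph{(i)} Let $I$ be an independent set of sites, and let $a_x\in[-1,1]$, for $x\in I$, be functions of the colors outside $I$. Then
\[
\P\Big(\text{no site of $I$ is crowded},\ \Big|\sum_{x\in I}a_x(\sigma_x-\Psi(h_x))\Big|>\delta|I|\Big)\leq2e^{-\delta^2|I|}\,.
\]

\emph{(ii)} For every edge set $F$,
\[
\P\big(\text{no endpoint of an edge in $F$ is crowded},\ c_F>\delta|F|/d\big)\leq e^{-\delta|F|/(2d)}\,.
\]
\end{lemma}
\begin{proof}
(i) Condition on the colors outside $I$ and on the edges not meeting $I$. This determines $h$ on $I$. Add the sites of $I$ one at a time, summing over their incident edges. A red site $x$ contributes the factor $(1+v)^{2dh_x}$. A blue site contributes
\[
w\prod_{\cC}\Big(1+\frac{(1+v)^{n_\cC}-1}w\Big)\,,
\]
where $\cC$ ranges over the current blue clusters and $n_\cC$ is the number of neighbors of $x$ in $\cC$. Since $w>1$, this is always at least $w(1+v/w)^{2d(1-h_x)}$. If $x$ is not crowded in the final configuration, then every $n_\cC\leq\sqrt d$, and the factor is at most $we^{\lambda(1-h_x)/w+O(1/\sqrt d)}$.

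Use the lower bound for the normalizing constant, and the upper bound for configurations with no crowded site in $I$. It follows that the probability of any given coloring of $I$, together with no site of $I$ being crowded, is at most $e^{O(|I|/\sqrt d)}$ times its probability under independent $\mathrm{Bernoulli}(\Psi(h_x))$ colors. Hoeffding's inequality finishes the proof.

(ii) Go through the edges $xy\in F$ in a fixed order, with a fixed choice of the endpoint $x$. If $xy$ currently lies on an open blue cycle, choose such a cycle by a fixed rule, and close both $xy$ and the other edge $xz$ of the cycle at $x$. Suppose this happens $j$ times. At the end no edge of $F$ is on a blue cycle, so the original configuration had $c_F\leq2j$. Its weight is at most $v^{2j}$ times the final weight.

To reverse the procedure, it suffices to know the $j$ edges $xy$ and, going backwards, each vertex $z$. This vertex is a neighbor of $x$ in the current cluster of $y$, so there are at most $\sqrt d$ choices for it if $x$ was not crowded. Hence the expectation of $e^{c_F}$, on the event that no endpoint is crowded, is at most $(1+e^2v^2\sqrt d)^{|F|}=e^{O(|F|d^{-3/2})}$. Now apply Markov's inequality.
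\end{proof}

Call a cluster \emph{fat} if it has more than $d^{11}$ vertices in $U$. We will color the fat clusters red, so only the other clusters can create crowded sites.

\begin{lemma}\label{lem:crowded}
With $\pi$-probability at least $1-\exp(-n/d^{58})$, at most $n/d^9$ sites of $U_{24}$ have more than $\sqrt d$ neighbors in a single non-fat cluster.
\end{lemma}
\begin{proof}
Otherwise there is a set $X$ of $\lceil n/d^{58}\rceil$ such sites at pairwise distances greater than $48$. For each $x\in X$, choose a neighbor $y_x$ in the corresponding cluster. There are $e^{O(|X|\log d)}$ possibilities for these data, and we fix one.

Define $u(z)=d^{-(j-1)/2}$ if $z$ is at distance $j\in\{1,\ldots,23\}$ from $X$, and $u(z)=0$ otherwise. A site at distance $j\leq24$ from $X$ has at most $j$ neighbors closer to $X$. Therefore $Du\leq13d^{-1/2}u$ at distances $1$ to $23$. Also $Du=1$ on $X$, $Du\leq d^{-11}$ at distance $24$, and $Du=0$ elsewhere.

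Explore the union $Y$ of the clusters of the $y_x$, each time testing an edge from a discovered site to an undiscovered one. Each test succeeds with conditional probability at most $v$, and $0\leq u\leq1$. The usual exponential supermartingale then gives
\[
\E\exp\Big(\sum_{z\in Y}u(z)-|X|-2\lambda\sum_{z\in Y}Du(z)\Big)\leq1\,.
\]
On our event, $\sum_Yu\geq\sqrt d\,|X|$ and $|Y\cap U|\leq d^{11}|X|$. The latter bound gives $\sum_YDu\leq13d^{-1/2}\sum_Yu+2|X|$. The exponent is thus at least $\frac12\sqrt d\,|X|$, and Markov's inequality beats the number of choices.
\end{proof}

\subsection{Regularity of the local field}
Let $\cH$ be the event that at most $n/d^9$ sites of $U_{24}$ are crowded. Given $\hat h:U\to\mathbb R$ and $E\subset U$, say that a configuration \emph{fits} $(\hat h,E)$ with precision $\delta$ if every $x\in U_{41}\setminus E$ is not crowded and satisfies
\[
|h_x-\hat h_x|\leq\delta\,,\qquad|h_x-D\Psi(h)(x)|\leq\delta\,.
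\]
The next lemma shows that very few pairs are needed, so that we can afford a union bound over them in Lemma~\ref{lem:rewire}.

\begin{lemma}\label{lem:net}
Fix $\delta=\delta(q)>0$. There is a family of at most $\exp(Cnd^{-8}\log d)$ pairs $(\hat h,E)$, each with $|E|\leq Cn/d^8$, such that
\[
\P(\cH\text{ holds and the configuration fits none of them})\leq\exp(-cn/d^9)\,.
\]
\end{lemma}
\begin{proof}
Let $\zeta=\delta q^{-16}/2$, and note that $h_x-D\Psi(h)(x)$ is the average of $\sigma_y-\Psi(h_y)$ over the neighbors $y$ of $x$. Suppose that this average exceeds $\zeta$ in absolute value at more than $n/d^8$ sites of $U_{25}$ with no crowded neighbor. Then some set $X$ of $\lceil n/(20d^{10})\rceil$ such sites have the same parity, the same sign of the average, and disjoint neighborhoods. Apply Lemma~\ref{lem:local}(i) to the union of these neighborhoods and sum over $X$. The probability is at most $\exp(-2d\zeta^2|X|+O(|X|\log d))\leq\exp(-cn/d^9)$.

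We may therefore assume that $|A|\leq4n/d^8$, where $A$ consists of the sites of $U_{25}$ that are crowded, have a crowded neighbor, or satisfy $|h_x-D\Psi(h)(x)|>\zeta$.

Let $D_U$ be the restriction of the matrix $D$ to $U$. By~\eqref{eq:return}, the trace of $D_U^{36}$ is at most $Cnd^{-18}$. Hence $D_U$ has at most $Cn/d^9$ eigenvalues of modulus above $d^{-1/4}$. In the span of their eigenvectors, take a $\sqrt{n/d^8}$-net $\mathcal N$ of the ball of radius $\sqrt n$, with $|\mathcal N|\leq\exp(n/d^8)$. For every $G:U\to[-1,1]$ there is then $\tilde G\in\mathcal N$ with
\begin{equation}\label{eq:net}
\|D_UG-\tilde G\|_2^2\leq d^{-1/2}\|G\|_2^2+n/d^8\,.
\end{equation}

Start with $\hat h^0=0$, $E_0=U_{25}$ and $a_0=0$, and define recursively
\begin{align*}
G_j&=(\Psi(h)-\Psi(\hat h^j))\one_{E_j}\,,&\hat h^{j+1}&=D_U\Psi(\hat h^j)+\tilde G_j\,,\\
a_{j+1}&=qa_j+2\zeta\,,&E_{j+1}&=\{x\in U_{26+j}:|h_x-\hat h^{j+1}_x|>a_{j+1}\}\,.
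\end{align*}
For $x\in U_{26+j}\setminus A$, splitting the neighbors of $x$ according to whether they lie in $E_j$ gives
\[
|h_x-\hat h_x^{j+1}|\leq\zeta+qa_j+|D_UG_j-\tilde G_j|(x)\,.
\]
By~\eqref{eq:net}, it follows that $|E_{j+1}|\leq|A|+\zeta^{-2}(d^{-1/2}|E_j|+n/d^8)$. Thus $|E_{16}|\leq Cn/d^8$, while $a_{16}\leq\delta$. The configuration fits $(\hat h^{16},A\cup E_{16})$. There are at most $|\mathcal N|^{16}$ possibilities for $\hat h^{16}$, and at most $\exp(Cnd^{-8}\log d)$ for the set.
\end{proof}

Call a site $x$ \emph{smooth} if $|h_x-\Psi(h_x)|<\kappa^2$ and $|h_x-h_y|<\kappa$ for all neighbors $y$ of $x$.

\begin{lemma}\label{lem:smooth}
The probability that $\cH$ holds and more than $3n/d^5$ sites of $U_{42}$ are not smooth is at most $\exp(-cn/d^9)$.
\end{lemma}
\begin{proof}
Let $\delta_1=\kappa^2/(5q)$. Choose $c_1=c_1(q)>0$ so that $\frac12(\Psi(s)-\Psi(t))^2\geq2c_1$ whenever $s,t\in[-1,2]$ and $|s-t|\geq\delta_1$. Then choose $\delta\leq\delta_1$ with $2(q+2)\delta\leq c_1$ and $\delta\log w\leq c_1/16$. Fix a pair $(\hat h,E)$ from Lemma~\ref{lem:net} that some configuration fits, and let
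\[
F=\{\text{edges }xy:x,y\in U_{41}\setminus E,\ |\hat h_x-\hat h_y|\geq\delta_1\}\,.
\]

Suppose first that $|F|\leq n/d^5$. All but $3n/d^5$ sites $x\in U_{42}$ are neither in $E$, nor adjacent to $E$, nor endpoints of edges in $F$. In a configuration that fits, such a site has $|h_x-h_y|\leq3\delta_1$ for all its neighbors $y$. Hence $|h_x-\Psi(h_x)|\leq\delta+3q\delta_1<\kappa^2$, and $x$ is smooth.

Now suppose that $|F|>n/d^5$. We show that the pair is unlikely to be fitted. Let $m=\Psi(\hat h)$, and write the edges of $F$ as $xy$ with $x$ even. The summand in~\eqref{eq:gain} equals
\[
\tfrac12(m_x-m_y)^2+(\sigma_x-m_x)(m_x-\sigma_y)+(\sigma_y-m_y)(m_y-m_x)\,.
\]
The first terms sum to at least $2c_1|F|$. In the second terms, replacing the first factor by $\sigma_x-\Psi(h_x)$ changes the sum by at most $q\delta|F|$. Split $F$ into $2d$ classes according to $y-x$, so that the endpoints within a class are distinct. The classes of size at most $\delta|F|/(2d)$ contribute at most $\delta|F|$ in absolute value. To each of the others apply Lemma~\ref{lem:local}(i), with $a_x=m_x-\sigma_y$. Outside an event of probability $4d\,e^{-c|F|/d}$, the second terms therefore sum to at least $-(q+2)\delta|F|$. The same argument applies to the third terms.

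By Lemma~\ref{lem:local}(ii), we may also assume that $c_F\leq\delta|F|/d$. Lemma~\ref{lem:rewire}, with $\Delta=c_1|F|$, bounds the probability of the remaining configurations by $\exp(-c_1|F|/(16d))$. In total, the pair is fitted with probability at most $\exp(-cn/d^6)$. Summing over the pairs in Lemma~\ref{lem:net} concludes the proof.
\end{proof}

\subsection{The two implications: proof of Proposition~\ref{prop:peierls}}
Fix an $\omega$ for which all the dominoes are mixed and the conclusion of Lemma~\ref{lem:crowded} holds. There are at most $n/d^{11}$ fat clusters, so with probability at least $q^{-n/d^{11}}$ they are all red. In that case $\cH$ holds.

Conditionally on this, the other clusters are colored independently, and each has at most $d^{11}$ vertices in $U$. The fat clusters lie in $S_M$. Let $\mathcal R$ be the set of red sites. By Chebyshev's inequality, each block $\Lambda\subset U$ satisfies, with probability $1-o(1)$,
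\begin{equation}\label{eq:faithful}
|\mathcal R\cap\Lambda|\leq\tfrac1qb^d+|S_M\cap\Lambda|+\tfrac1db^d\,,\qquad|\mathcal R\cap S_M\cap\Lambda|\geq\tfrac1q|S_M\cap\Lambda|-\tfrac1db^d\,.
\end{equation}
Let $\cE$ be the event that all the dominoes are mixed, $\cH$ holds, and~\eqref{eq:faithful} holds for both blocks in at least $3/4$ of the dominoes. By Markov's inequality and Lemma~\ref{lem:crowded},
\[
\pi(\text{all the dominoes are mixed})\leq e^{-n/d^{58}}+2q^{n/d^{11}}\,\P(\cE)\,.
\]
It thus suffices to prove that $\P(\cE)\leq\exp(-cn/d^9)$. By Lemma~\ref{lem:smooth}, we may assume that all but $3n/d^5$ sites of $U_{42}$ are smooth.

By~\eqref{eq:kappa}, a smooth site has $h_x\notin[\frac1q+\kappa,\frac1q+2\kappa]$. So every edge of $U_{42}$ that leaves $Y=\{x:h_x>\frac1q+\kappa\}$ has a non-smooth endpoint, and there are at most $6n/d^4$ such edges. Within each domino, $U_{42}$ is a box with sides at most $2b$. By isoperimetry, the smaller of $Y$ and its complement in these boxes have total size at most $6n/d^2$. Consequently, at least $3/4$ of the dominoes are of one of two types:
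\begin{itemize}
\item \emph{balanced}: all but an $O(1/d)$ fraction of the sites have $h_x\leq\frac1q+\kappa$;
\item \emph{unbalanced}: all but an $O(1/d)$ fraction of the sites have $h_x\geq\frac1q+2\kappa$.
\end{itemize}

In an unbalanced domino, both blocks have red density at least $\frac1q+2\kappa-o(1)$. If~\eqref{eq:faithful} holds there, both blocks are high, so the domino is not mixed. On $\cE$, at least half of the dominoes are therefore balanced, mixed and satisfy~\eqref{eq:faithful}. Each of these has a block that is not low, and so contains at least $\epsilon b^d/(2q)$ sites of $\mathcal R\cap S_M$. If $\Xi$ denotes the number of sites of $\mathcal R\cap S_M$ in balanced dominoes, then $\Xi\geq\epsilon n/(8q)$.

Now condition on $\sigma$. This determines the balanced dominoes and makes the red edges independent. If $x\in S_M$, then either more than $M$ open self-avoiding paths with fewer than $r$ edges start at $x$, or one with $r$ edges does. The former has probability at most $rq^r/M$. The expected number of open red paths of length $r$ from $x$ that avoid $Y$ is at most $(\lambda(\frac1q+\kappa))^r$. The balanced dominoes contain $O(n/d)$ sites of $Y\cup(U\setminus U_1)$, and the expected number of sites joined to these by open paths of length at most $r$ is $O(n/d)$. By~\eqref{eq:M}, we conclude that $\E[\Xi\mid\sigma]\leq\epsilon n/(10q)$.

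Finally, $\Xi$ depends only on the $O(dn)$ edges within distance $M$ of $U$, and each of them changes it by at most $2M$. The bounded differences inequality gives $\P(\Xi\geq\epsilon n/(8q)\mid\sigma)\leq e^{-cn/d}$, as required.\qed

\section{Large clusters under the free measure}\label{sec:free}

\subsection{Contours and the transition point}
Let $\lambda\in[\frac12,\lambda_+)$. Proposition~\ref{prop:peierls} concerns local events, so it holds for $\pi^0$ whenever $\pi^0=\pi^1$. Taking limits from the left, it holds for $\pi^0$ at every such $\lambda$.

View the blocks as the vertices of a copy of $\Z^d$, and set $\eta(\Lambda)=0$ if $\Lambda$ is low and $\eta(\Lambda)=1$ otherwise. An edge across which $\eta$ changes is a mixed domino, and any $j$ edges include at least $j/(2d)$ disjoint ones. Hence
\begin{equation}\label{eq:tau}
\pi^0(\eta\text{ changes across each of $j$ given edges})\leq e^{-\tau j}\,,\qquad\tau=b^d/d^{61}\,.
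\end{equation}
Call two edges adjacent if they lie in a common unit square. The \emph{contours} are the connected components of the set of edges across which $\eta$ changes. By~\eqref{eq:tau} they are a.s.\ finite. A contour $\gamma$ has an even number of edges in every unit square, and the squares generate the cycle space. So $\gamma$ is the edge boundary of a finite set of blocks, its \emph{interior}, which has at most $|\gamma|^2$ elements. It follows that at most $(Cd)^j$ possible contours of size $j$ enclose a given block.

A given block is thus enclosed by finitely many contours a.s., and by none with probability $1-o(1)$. Modulo $2$, the sum of $\eta$ and the indicators of all the interiors is a constant function $\eta_\infty$, and by ergodicity $\eta_\infty$ is deterministic. Call $\lambda$ \emph{disordered} if $\eta_\infty=0$ and \emph{ordered} otherwise. A given domino is mixed with probability $o(1)$, so
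\begin{equation}\label{eq:dichotomy}
\pi^0(0\in S_M)\leq2\epsilon\ \text{ if $\lambda$ is disordered}\,,\qquad\pi^0(0\in S_M)\geq\kappa/2\ \text{ if $\lambda$ is ordered}\,.
\end{equation}

\begin{lemma}\label{lem:point}
There is a disordered $\lambda_*\in[\frac12,\lambda_+)$ at which $\theta^1>0$.
\end{lemma}
\begin{proof}
At $\lambda=\frac12$, counting paths gives $\pi^0(0\in S_M)\leq2/M<\kappa/2$, so this point is disordered.

Suppose that $\lambda_1=(\lambda_c+\lambda_+)/2$ were disordered. For $\lambda\leq\lambda_1$, the endpoints of an edge $e$ are connected off $e$ with probability at most $2\epsilon+O(1/d)$. Indeed, either they lie in $S_M$, or they are joined by an open path of length at most $M$. By~\eqref{eq:free}, at $\lambda_1$ we get
\[
f\leq\log q+\frac{\lambda_1}{2q}+\lambda_1\epsilon+O(1/d)\,.
\]
On the other hand, $Z_L\geq\sum_\sigma w^{\#\{\text{blue sites}\}}\prod_{xy}K(\sigma_x,\sigma_y)$. Jensen's inequality, with i.i.d.\ colors of red density $a=w/q$, gives
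\begin{align*}
f&\geq-a\log a-(1-a)\log\frac{1-a}w+\frac{\lambda_1}2\Big(a^2+\frac{(1-a)^2}w\Big)-O(1/d)\\
&=\log q+\frac{\lambda_1}{2q}+(\lambda_1-\lambda_c)\frac{(q-2)^2}{2qw}-O(1/d)\,.
\end{align*}
For small $\epsilon$ this is a contradiction, so $\lambda_1$ is ordered.

Let $\lambda_*\leq\lambda_1$ be the supremum of the disordered values. By~\eqref{eq:dichotomy}, monotonicity and one-sided continuity, $\lambda_*$ is disordered and $\pi^1(0\in S_M)\geq\kappa/2$ there. Thus $\pi^0\neq\pi^1$ at $\lambda_*$, which implies $\theta^1>0$.
\end{proof}

\subsection{Long paths in the disordered phase}
A low block may still contain a small density of large clusters, and we must show that these are isolated. Let $\ell=d^3$ and $B=d^5$. For a finite set $X\subset\Z^d$, put $V_x=x+[0,B)^d$ and $V=\bigcup_{x\in X}V_x$. Call $X$ \emph{sparse} if its points are at pairwise $\ell^\infty$-distances at least $3B$ and
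\begin{equation}\label{eq:sparse}
|V\cap Y|\leq B\,|\partial Y|\qquad\text{for all finite }Y\subset\Z^d\,.
\end{equation}

\begin{lemma}\label{lem:paths}
If $\lambda$ is disordered and $X$ is sparse, then
\[
\pi^0(\text{an open self-avoiding path of length $\ell$ starts at every }x\in X)\leq(\lambda_+/q)^{\ell|X|/2}\,.
\]
\end{lemma}
\begin{proof}
Fix a self-avoiding path $P_x$ of length $\ell$ from each $x\in X$, and let $\Gamma$ be their union. We bound $\pi^0(\Gamma\text{ open})$ by spreading many translates of $\Gamma$ through $V$. Let $k=70$ and $J=\lceil(k/d)^kB^d\rceil$. For $z_1,\ldots,z_J\in[0,B)^d$, let $\Gamma^*=\bigcup_j(\Gamma+z_j)$. By the FKG inequality,
\begin{equation}\label{eq:fkg}
\pi^0(\Gamma\text{ open})^J\leq\pi^0(\Gamma^*\text{ open})\,.
\end{equation}
List the edges of the translated paths, path by path and in order along each path, as $e_t=x_ty_t$ for $1\leq t\leq\mathsf T=J\ell|X|$. Here $y_t$ is the later endpoint. Call $t$ \emph{exceptional} if $y_t$ also lies on another of the translated paths. Let $\one^*$ be the indicator of the vertex set of $\Gamma^*$, and put $\mu=\sum_jD^k(z_j,\cdot)$.

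\smallskip\noindent\emph{Step 1: choice of the translates.}
We claim that the $z_j$ can be chosen so that there are $O(\mathsf T/d)$ exceptional $t$ and
\begin{equation}\label{eq:translates}
\sum_t\sum_{i=1}^{k+M}D^i\one^*(y_t)=o(\mathsf T)\,,\qquad\|\mu\|_2^2\leq8J^2/B^d\,.
\end{equation}
Take them i.i.d.\ uniform. Translates of different paths $P_x$ are too far apart to contribute to one another. The other translates of the same path contribute at most $(\ell+1)J/B^d=O(1/d)$ in expectation, both to the probability that $t$ is exceptional and to each $D^i\one^*(y_t)$.

For the contribution of a path to itself, let $P$ be its vertex set. By Jensen's inequality for the spectral measure and~\eqref{eq:return},
\[
\|D\one_P\|_2^2\leq|P|^{3/4}\langle\one_P,D^8\one_P\rangle^{1/4}\leq|P|\big(|P|(4/d)^4\big)^{1/4}=o(\ell)\,.
\]
Hence $\langle\one_P,D^i\one_P\rangle=o(\ell)$ for all $i\geq1$. Lastly, $\E\|\mu\|_2^2\leq J(k/d)^k+J^2/B^d\leq2J^2/B^d$. The claim follows from Markov's inequality.

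\smallskip\noindent\emph{Step 2: opening $\Gamma^*$ leaves most blocks low.}
Let $\psi=\pi^0(\cdot\mid\Gamma^*\text{ open})$ and $\chi(z)=\psi(z\in S_M)$. Let $\Sigma$ be the total size of the contours whose interiors meet $V$. Distinct contours are edge-disjoint, so by~\eqref{eq:tau},
\[
\pi^0[e^{\tau\Sigma/2}]\leq\exp\Big(|V|\sum_{j\geq1}(Cd)^je^{-\tau j/2}\Big)\leq e^{|X|}\,.
\]
Since $\pi^0(\Gamma^*\text{ open})\geq e^{-C\mathsf T\log d}$, Jensen's inequality gives $\psi[\Sigma]\leq C\tau^{-1}\mathsf T\log d$. As $\lambda$ is disordered, every block that is not low lies inside a contour. By~\eqref{eq:sparse}, the $\psi$-expected number of sites of $V$ in such blocks is at most
\[
Bb^{d-1}\psi[\Sigma]\leq Cd^{67}(\log d)\,J|X|=o(|V|)\,.
\]
Let $V_x^+$ be the $(\ell+k)$-neighborhood of $V_x$. The blocks contained in $V_x$ cover all but an $O(1/d)$ fraction of $V_x^+$. Therefore
\begin{equation}\label{eq:chi}
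\sum_{x\in X}\sum_{z\in V_x^+}\chi(z)\leq(\epsilon+o(1))B^d|X|\,.
\end{equation}

\smallskip\noindent\emph{Step 3: opening the edges one at a time.}
Let $\psi_t=\pi^0(\cdot\mid e_1,\ldots,e_{t-1}\text{ open})$, which is dominated by $\psi$. If $t$ is not exceptional, then $\psi_t(e_t\text{ open})\leq(v/q)e^{qu_t}$, where $u_t$ is the $\psi_t$-probability that $y_t$ is connected to $x_t$ off $e_t$.

Follow such a connection from $y_t$ until it first reaches another vertex of $\Gamma^*$. None of the edges used is among $e_1,\ldots,e_{t-1}$, so each is open with conditional probability at most $v$. Either this path has at most $k+M$ edges, or the vertex reached after $k$ steps lies in $S_M$ even when the first $k$ edges are closed. Thus
\[
u_t\leq\sum_{i=1}^{k+M}\lambda^iD^i\one^*(y_t)+\lambda^kD^k\chi(y_t)\,.
\]
For $y\in P_x$, the Cauchy--Schwarz inequality and $\chi^2\leq\chi$ give
\[
\sum_jD^k\chi(y+z_j)=\sum_z\mu(z)\chi(y+z)\leq\|\mu\|_2\Big(\sum_{z\in V_x^+}\chi(z)\Big)^{1/2}\,.
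\]
Summing over $y$ and $x$, and using~\eqref{eq:translates}, \eqref{eq:chi} and concavity of the square root, we get $\sum_tu_t\leq(3q^k\sqrt\epsilon+o(1))\mathsf T$. For exceptional $t$ we use the trivial bound $1=(v/q)e^{O(\log d)}$. By~\eqref{eq:fkg},
\[
\pi^0(\Gamma\text{ open})\leq\Big(\frac vq\,\exp\big(3q^{71}\sqrt\epsilon+o(1)\big)\Big)^{\ell|X|}\,.
\]
We require $\epsilon$ to satisfy $3q^{71}\sqrt\epsilon\leq\frac13\log(q/\lambda_+)$. Summing over the at most $(2d)^{\ell|X|}$ choices of paths completes the proof.
\end{proof}

\subsection{The surface-order bound: proofs of Theorems~\ref{thm:main} and~\ref{thm:ld}}\label{sec:trees}
Fix $d\geq d_0(q)$ and $\lambda=\lambda_*$. Constants may now depend on $d$, but not on $\alpha$. We prove~\eqref{eq:ld} by finding a large sparse set among the large clusters.

Let $R=8B^d$. A \emph{$0$-tree} rooted at $x$ is the set $\{x\}$. An \emph{$i$-tree} rooted at $x$ is the union of two $(i-1)$-trees, rooted at $x$ and at some $y$ with $\|y-x\|_\infty=R^i$. By induction, an $i$-tree lies within distance $2R^i$ of its root, its two halves are at distance at least $R^i/2$, and it has $2^i$ points. There are at most $R^{4d\,2^i}$ such trees with a given root. Moreover, any $s\geq2$ points of a tree span a distance at least $R^{\lceil\log_2s\rceil}/2\geq Rs/4$.

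Given $\alpha$, choose $i\geq1$ with $2^i\geq\log(2e/\alpha)$, and let $M'=(2R^i)^d$. A cluster with more than $M'$ vertices has $\ell^\infty$-diameter at least $2R^i$. It therefore contains an $i$-tree rooted at any of its points, and an open self-avoiding path of length $\ell$ starts at each of its points. For a large constant $C_0=C_0(d)$, set
\[
\rho=\big\lceil(C_0\,2^iB^d\alpha^{1/d}L)^{1/d}\big\rceil\,,\qquad j=\lceil\alpha L^d/\rho^d\rceil\,.
\]
For large $L$ we have $2^ij\geq c\,\alpha^{1-1/d}L^{d-1}$.

\begin{lemma}\label{lem:sparse}
For large $L$, every union $X$ of $j$ many $i$-trees, rooted at distinct points of a coset of $\rho\Z^d$, is sparse.
\end{lemma}
\begin{proof}
The separation condition is clear. It suffices to check~\eqref{eq:sparse} for connected $Y$. If $Y$ meets only one box $V_x$, then each line in the first coordinate direction that meets $V\cap Y$ contains at most $B$ of its points and at least one edge of $\partial Y$. If $Y$ meets $s\geq2$ boxes, all from one tree, then $|\partial Y|\geq\operatorname{diam}Y\geq Rs/4-B\geq B^ds$. In both cases~\eqref{eq:sparse} holds.

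Suppose then that $Y$ meets boxes from at least two trees. The cubes of side $\lfloor\rho/2\rfloor$ centered at the roots are disjoint. Being connected, $Y$ has at least $\rho/8$ sites in the cube of each tree that it meets. If $Y$ fills less than half of such a cube, then the cube contains at least $c\rho^{1/2}$ edges of $\partial Y$. These trees contribute at most $C2^iB^d\rho^{-1/2}|\partial Y|\leq|\partial Y|$ to $|V\cap Y|$. The number of cubes that are at least half filled is at most
\[
\min\{j,C|Y|/\rho^d\}\leq j^{1/d}\big(C|Y|/\rho^d\big)^{1-1/d}\leq C\alpha^{1/d}L\rho^{-d}|\partial Y|\,.
\]
Each of their trees contributes at most $2^iB^d$. For large $C_0$, the total is again at most $|\partial Y|$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:ld}}}]
If $|S_{M'}\cap\Lambda_L|\geq\alpha L^d$, then some coset of $\rho\Z^d$ contains $j$ points of $S_{M'}\cap\Lambda_L$. A coset has at most $2j/\alpha$ points in $\Lambda_L$, so there are at most $\rho^d(2e/\alpha)^j$ choices for these points. Choose an $i$-tree rooted at each of them within its cluster. By Lemmas~\ref{lem:paths} and~\ref{lem:sparse},
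\[
\pi^0\big(|S_{M'}\cap\Lambda_L|\geq\alpha L^d\big)\leq\rho^d(2e/\alpha)^j\Big(R^{4d}(\lambda_+/q)^{\ell/2}\Big)^{2^ij}\leq\rho^d\exp(-2^ij)\,.
\]
The last inequality holds because $d\log R$ is of order $d^2\log d$, whereas $\ell=d^3$ and $d\geq d_0(q)$. This proves~\eqref{eq:ld} at $\lambda_*$, with $M'$ in place of $M$.

Since $\alpha$ is arbitrary, the ergodic theorem gives $\theta^0=0$ at $\lambda_*$, while $\theta^1>0$ there by Lemma~\ref{lem:point}. Hence $\lambda_*$ corresponds exactly to $p=p_c$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:main}}}]
By Theorems~\ref{thm:ld} and~\ref{thm:criterion}, Glauber dynamics at $p_c$ has spectral gap at most $\exp(-cL^{d-1})$. The comparisons of gaps recalled in~\S\ref{sec:prelims} transfer this bound to Chayes--Machta and Swendsen--Wang dynamics, and~\eqref{eq:gap} gives the lower bounds on $\tmix$. The upper bounds were explained in~\S\ref{sec:prelims}.
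\end{proof}

\end{document}
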